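\documentclass[12pt,letterpaper]{amsart}
\usepackage{geometry,mathpazo}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{url,setspace}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\zb}{\overline{z}}
\newcommand{\D}{\Omega}
\newcommand{\Dc}{\overline{\Omega}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Dom}{Dom}
\usepackage{hyperref}
\title[Compact commutators and the $\dbar$-Neumann operator]
{A short proof that commutators of the Bergman projection detect
compactness of the $\dbar$-Neumann operator}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
\c{C}elik and \c{S}ahuto\u{g}lu proved that, on a bounded pseudoconvex domain
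in $\C^n$ and for $1\leq q\leq n-1,$ the $\dbar$-Neumann operator $N_{p,q+1}$
is compact exactly when the Bergman projection on $(p,q)$-forms has compact
commutators with $\zb_1,\ldots,\zb_n.$ We derive their theorem from one
inequality, obtained by adding up H\"ormander's estimate over translates of a
Gaussian weight. The same proof covers $q=0,$ and so it answers D'Angelo's
question about Hankel operators on the Bergman space.
\end{abstract}

\maketitle

The aim of this paper is to give a simple proof of the theorem of \c{C}elik and
\c{S}ahuto\u{g}lu \cite[Theorem 1]{CS14} that describes compactness of the
$\dbar$-Neumann operator through commutators of the Bergman projection. We
obtain all six of their equivalent conditions, on every bounded pseudoconvex
domain, from a single lemma. The lemma does not depend on the degree of the
forms. As a result Theorem \ref{Thm1} below also includes the case of functions,
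which was left open in \cite{CS14}.

Catlin and D'Angelo \cite{CD97} showed that the Bergman projection $P$ has
compact commutators with multiplication operators $\phi,$ smooth up to the
boundary, when $N_{0,1}$ is compact. Versions for forms are in
\cite[Proposition 4]{FS01} and \cite[Proposition 4.1]{StraubeBook}. On the
Bergman space $A^2(\D),$ the commutator $[\phi,P]$ is the Hankel operator
$H_\phi f=(I-P)(\phi f).$ The converse problem is known as D'Angelo's question
(see \cite[Remark 2]{FS01} and \cite{SZ17}).

\begin{question}\label{Question}
Suppose that $\D$ is bounded and pseudoconvex and that $H_\phi$ is compact on
$A^2(\D)$ for every $\phi\in C(\Dc).$ Must $N_{0,1}$ be compact?
\end{question}

The answer was known to be yes on convex domains, by Fu and Straube
\cite{FS98}, and on smooth Hartogs domains in $\C^2,$ by \c{S}ahuto\u{g}lu and
Zeytuncu \cite{SZ17}. Pseudoconvexity cannot be dropped \cite{CS12}. We know of
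no earlier answer in general. The theorem of \cite{CS14} settles the analogous
question on $(p,q)$-forms with $q\geq 1.$ Saber \cite{Saber18} gave a version of
it under a weaker convexity hypothesis, again in positive degree.

The proof in \cite{CS14} writes a $\dbar$-closed $(p,q+1)$-form as
$\sum g_j\wedge d\zb_j,$ with $\dbar$-closed forms $g_j$ of controlled norm. This
decomposition passes through forms of degree $q-1$ and fails for $q=0.$ It relies
on an $L^2$ bound, on nonsmooth domains, for each $\zb$-derivative of each
coefficient of a form in $\Dom(\dbar)\cap\Dom(\dbar^*).$ Two further lemmas give
compactness of the canonical solution operators in degrees $q+1$ and $q+2,$ and
Range's formula then gives compactness of $N_{p,q+1}.$ None of these steps is
needed here. Our only analytic tool is H\"ormander's weighted estimate, which
already underlies the existence of the $\dbar$-Neumann operator.

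\section{Background and Main Results}

Throughout, $\D\subset\C^n$ is a bounded pseudoconvex domain, with no assumption
on its boundary, and $0\leq p\leq n.$ We write $L^2_{(p,q)}(\D)$ for the Hilbert
space of square integrable $(p,q)$-forms. The domain of $\dbar$ consists of the
forms $f$ for which $\dbar f,$ in the sense of distributions, is square
integrable. Its kernel is $K^2_{(p,q)}(\D),$ and the Bergman projection $P_{p,q}$
is the orthogonal projection onto this kernel. We use the same symbol for a
function and for the operator of multiplication by it.

By a \emph{Gaussian with parameter $t>0$} we mean a function
\[w(z)=c\,e^{-t|z-a|^2},\qquad c>0,\ a\in\C^n.\]
Both $w$ and $1/w$ are bounded on $\D,$ and the complex Hessian of $-\log w$ is
$t$ times the identity matrix. For such weights H\"ormander's theorem
\cite{Hormander65}, in the form given in \cite[Lemma 4.4.1]{HormanderBook},
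reads as follows.

\begin{theorem*}[H\"ormander]
Let $w$ be a Gaussian with parameter $t,$ let $0\leq r\leq n-1,$ and let
$g\in K^2_{(p,r+1)}(\D).$ Then some $v\in L^2_{(p,r)}(\D)$ satisfies $\dbar v=g$
and
\[\int_\D|v|^2w\leq\frac{2}{t}\int_\D|g|^2w.\]
\end{theorem*}

For $0\leq q\leq n-1$ the operator $\Box=\dbar\dbar^*+\dbar^*\dbar$ on
$L^2_{(p,q+1)}(\D)$ has a bounded inverse $N=N_{p,q+1},$ the $\dbar$-Neumann
operator (see \cite[Theorem 2.9]{StraubeBook}). Put $S=\dbar^*N.$ We recall the
standard consequences of the equation $g=\dbar Sg+\dbar^*\dbar Ng.$ Pairing it
with $Ng$ gives
\begin{equation}\label{EqnEnergy}
\|Sg\|^2+\|\dbar Ng\|^2=\langle g,Ng\rangle,
\end{equation}
so $S$ and $\dbar N$ are bounded. Since the range of $\dbar^*$ is orthogonal to
the kernel of $\dbar,$ the form $Sg$ is the unique solution of
$\dbar f=P_{p,q+1}g$ orthogonal to $K^2_{(p,q)}(\D).$ Thus
\begin{equation}\label{EqnS}
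\dbar S=P_{p,q+1},\qquad P_{p,q}S=0,\qquad
S\dbar=I-P_{p,q}\ \text{ on }\Dom(\dbar).
\end{equation}
The last identity is Kohn's formula.

\begin{theorem}\label{Thm1}
For a bounded pseudoconvex domain $\D\subset\C^n$ and integers $0\leq p\leq n$
and $0\leq q\leq n-1,$ each of the following conditions implies all the others:
\begin{itemize}
\item[i.] $N_{p,q+1}$ is a compact operator on $L^2_{(p,q+1)}(\D);$
\item[ii.] the restriction of $\dbar^*N_{p,q+1}$ to $K^2_{(p,q+1)}(\D)$ is
compact;
\item[iii.] for $j=1,\ldots,n,$ the restriction of $[P_{p,q},\zb_j]$ to
$K^2_{(p,q)}(\D)$ is compact;
\item[iv.] for $j=1,\ldots,n,$ the operator $[P_{p,q},\zb_j]$ is compact on
$L^2_{(p,q)}(\D);$
\item[v.] for every $\phi\in C(\Dc),$ the operator $[P_{p,q},\phi]$ is compact on
$L^2_{(p,q)}(\D);$
\item[vi.] for every $\phi\in C(\Dc),$ the restriction of $[P_{p,q},\phi]$ to
$K^2_{(p,q)}(\D)$ is compact.
\end{itemize}
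\end{theorem}

For $q\geq 1$ this is \cite[Theorem 1]{CS14}. For $p=q=0$ the equivalence of the
last four conditions is due to Haslinger \cite{Haslinger08}. The difficulty lies
in getting from the commutators back to i., and this is the part of our proof
that is new. The other implications are proved by known arguments, which we
include in full.

The case $p=q=0$ answers Question \ref{Question}.

\begin{corollary}\label{Cor1}
On a bounded pseudoconvex domain $\D\subset\C^n$ the following conditions are
equivalent:
\begin{itemize}
\item[a.] $N_{0,1}$ is compact;
\item[b.] $\dbar^*N_{0,1}$ is compact on the $(0,1)$-forms with coefficients in
$A^2(\D);$
\item[c.] $H_{\zb_1},\ldots,H_{\zb_n}$ are compact on $A^2(\D).$
\end{itemize}
\end{corollary}

\section{Proof of Theorem \ref{Thm1}}

We prove one lemma and apply it twice, first to $S$ and then to $N.$

\begin{lemma}\label{LemMain}
Let $0\leq r\leq n$ and $\ep>0.$ There are Gaussians $w_1,\ldots,w_m$ and a
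constant $C$ such that every $f\in L^2_{(p,r)}(\D)\cap\Dom(\dbar)$ satisfies
\begin{equation}\label{EqnMain}
\|f\|^2\leq\ep\|\dbar f\|^2+C\sum_{j=1}^m\|P_{p,r}(w_jf)\|^2.
\end{equation}
Consequently, let $T$ be a bounded operator from a Hilbert space to
$L^2_{(p,r)}(\D),$ with range in $\Dom(\dbar)$ and with $\dbar T$ bounded. If
$P_{p,r}wT$ is compact for every Gaussian $w,$ then $T$ is compact.
\end{lemma}

\begin{proof}
Let $w$ be a Gaussian with parameter $t=4/\ep,$ and let $v$ be the solution of
$\dbar v=\dbar f$ given by H\"ormander's theorem (if $r=n,$ take $v=0$). The form
$h=f-v$ lies in $K^2_{(p,r)}(\D),$ so
$\langle wf,h\rangle=\langle P_{p,r}(wf),h\rangle.$ Expanding $|v|^2=|f-h|^2$ and
using $2xy-wy^2\leq x^2/w,$ we get
\begin{equation}\label{EqnOneWeight}
\begin{split}
\int_\D|f|^2w
&=\int_\D|v|^2w+2\operatorname{Re}\langle P_{p,r}(wf),h\rangle-\int_\D|h|^2w\\
&\leq\frac{\ep}{2}\int_\D|\dbar f|^2w+\int_\D\frac{|P_{p,r}(wf)|^2}{w}.
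\end{split}
\end{equation}

The integral $\int_{\C^n}e^{-t|z-a|^2}dV(a)$ is a positive constant independent
of $z.$ Since $\Dc$ is compact, we can approximate it uniformly for $z\in\Dc,$
first by the integral over a large cube and then by a Riemann sum. After
multiplying by a constant we obtain Gaussians $w_1,\ldots,w_m,$ all with
parameter $t,$ such that
\[1\leq w_1+\cdots+w_m\leq 2\quad\text{on }\Dc.\]
Adding the inequalities \eqref{EqnOneWeight} for these weights gives
\eqref{EqnMain}, with $C=\max_j\sup_\D(1/w_j).$

For the last assertion, let $x_k\to0$ weakly with $\|x_k\|\leq 1.$ Then
$\|P_{p,r}(w_jTx_k)\|\to 0$ for each $j,$ so \eqref{EqnMain} gives
$\limsup_k\|Tx_k\|^2\leq\ep\|\dbar T\|^2.$ As $\ep$ is arbitrary,
$\|Tx_k\|\to0.$ Hence $T$ is compact.
\end{proof}

\begin{remark}
The use of weights with large Hessian to prove compactness is Catlin's idea
\cite{Catlin84}. His weights have uniformly bounded logarithms, and their
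existence is a condition on the boundary. In Lemma \ref{LemMain} only the
\emph{sum} of the weights is bounded above and below independently of $\ep.$ This
can be arranged on any bounded domain, at the price of the terms $P_{p,r}(w_jf).$
Gaussian weights were used by Boas and Straube \cite{BS90} to pass from Sobolev
regularity of the Bergman projections to that of the $\dbar$-Neumann operator.
Weighted estimates were used by \c{S}ahuto\u{g}lu \cite{Sahutoglu12} to localize
compactness of Hankel operators. The passage from an estimate such as
\eqref{EqnMain} to compactness is standard; see, for instance, \cite{CD97}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{Thm1}]
As before, $N=N_{p,q+1}$ and $S=\dbar^*N.$ We begin with the main implication.

v. $\Rightarrow$ i. Let $w$ be any Gaussian. By \eqref{EqnS}, the operator
$\dbar S$ is bounded and
\[P_{p,q}wS=[P_{p,q},w]S.\]
The right hand side is compact by v. Hence $S$ is compact on
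$L^2_{(p,q+1)}(\D),$ by Lemma \ref{LemMain} with $r=q.$

Next let $E:L^2_{(p,q)}(\D)\to L^2_{(p,q+1)}(\D)$ be the bounded operator
$Ef=\dbar w\wedge f.$ For $g,h\in L^2_{(p,q+1)}(\D),$ the identity
$P_{p,q+1}=\dbar S$ and the product rule give
\begin{align*}
\langle P_{p,q+1}(wNg),h\rangle
&=\langle Ng,w\,\dbar Sh\rangle\\
&=\langle Ng,\dbar(wSh)-ESh\rangle
=\langle wSg-E^*Ng,Sh\rangle.
\end{align*}
In the last step we used that $Ng\in\Dom(\dbar^*)$ and $wSh\in\Dom(\dbar).$ Thus
\[P_{p,q+1}wN=S^*(wS-E^*N),\]
which is compact because $S^*$ is. Also $\dbar N$ is bounded, by
\eqref{EqnEnergy}. Hence $N$ is compact, by Lemma \ref{LemMain} with $r=q+1.$

i. $\Rightarrow$ ii. By \eqref{EqnEnergy} we have $\|Sg\|^2\leq\|g\|\|Ng\|.$ So
$S$ takes weakly null sequences to norm null sequences whenever $N$ does.

ii. $\Rightarrow$ iii. If $f\in K^2_{(p,q)}(\D),$ then
$d\zb_j\wedge f=\dbar(\zb_jf)$ belongs to $K^2_{(p,q+1)}(\D)$ and depends
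boundedly on $f.$ By Kohn's formula,
\begin{equation}\label{EqnHankel}
[P_{p,q},\zb_j]f=-(I-P_{p,q})(\zb_jf)=-S(d\zb_j\wedge f).
\end{equation}

iii. $\Rightarrow$ iv. Multiplication by $z_j$ preserves $K^2_{(p,q)}(\D),$ so
its adjoint $\zb_j$ preserves the orthogonal complement. Therefore
$[P_{p,q},\zb_j]$ vanishes on that complement.

iv. $\Rightarrow$ v. Here we argue as in \cite{CS14}. The functions
$\phi\in C(\Dc)$ for which $[P_{p,q},\phi]$ is compact form a closed subspace,
since $\|[P_{p,q},\phi]\|\leq 2\sup|\phi|.$ The identities
\[[P_{p,q},\phi\psi]=[P_{p,q},\phi]\psi+\phi[P_{p,q},\psi],\qquad
[P_{p,q},\overline{\phi}]=-[P_{p,q},\phi]^*\]
show that this subspace is an algebra stable under conjugation. It contains
$1,\zb_1,\ldots,\zb_n,$ so it equals $C(\Dc)$ by the Stone--Weierstrass theorem.

Conditions i.--v. are therefore equivalent. Finally, v. gives vi. by restriction,
and vi. gives iii. on taking $\phi=\zb_j.$
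\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor1}]
Take $p=q=0$ in Theorem \ref{Thm1}, so that $K^2_{(0,0)}(\D)=A^2(\D).$ Then a. is
condition i. and c. is condition iii. Condition ii. implies b. because forms with
holomorphic coefficients are $\dbar$-closed. Lastly, b. implies c. because
\eqref{EqnHankel} says that $H_{\zb_j}f=\dbar^*N_{0,1}(f\,d\zb_j)$ for
$f\in A^2(\D).$
\end{proof}

\end{document}
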